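\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\exit}{exit}
\DeclareMathOperator{\last}{end}

\title{Epoch Trees: Dynamic Optimality on the Word RAM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study dictionaries that compete, on every sequence of requests, with the best offline binary search tree (BST). We introduce the \emph{epoch tree}, a deterministic linear-space dictionary for $w$-bit integers. Its total running time on predecessor queries, insertions and deletions is within a constant factor of the cost of the best offline BST. This holds even if the offline tree has $w^{O(1)}$ fingers and may rotate at all of them. The analysis rests on a new lower bound for such multi-finger trees. We also show how to transform any deterministic $c$-competitive BST into one that is $O(c+\log k)$-competitive against trees with $k$ fingers and rotations, for all $k$ at once. As a consequence, the best competitive ratio against $k$ fingers is $\Theta(\log k)$ whenever $k=\log^{\Omega(1)}n$.
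\end{abstract}

\section{Introduction}
\label{s:intro}

A search tree that restructures itself can serve many sequences of requests much faster than its worst case suggests. The most demanding way to measure this is to compare it with $\OPT(X)$, the cost of the best BST that knows the sequence $X$ in advance. Sleator and Tarjan conjectured that splay trees have cost $O(\OPT(X))$~\cite{ST85}. It is open whether any online BST does (see~\cite{Iac13} for a survey). The best published competitive ratio on $n$ keys is $O(\log\log n)$. It was obtained for Tango trees~\cite{DHIP07} and recently for the greedy algorithm~\cite{Lew26}, and splay trees are now known to come close to it~\cite{CHH26}.

\paragraph{Leaving the BST model.} One can keep the benchmark and give the online algorithm a stronger machine. The unified bound, for example, was reached by a structure that is not a BST~\cite{BCDI07} long before it was reached by a BST~\cite{CQW26}. For $\OPT$ itself, the question has been raised for pointer machines~\cite{Dem12}. Blum, Chawla and Kalai showed that $O(\OPT(X))$ comparisons suffice, but their algorithm needs exponential time~\cite{BCK03}. On the word RAM, hashing makes successful searches trivial, so the question concerns predecessor queries. For these there are optimal worst-case structures and structures that adapt to a finger or to a fixed distribution~\cite{FW93,PT14,AT07,BFHM16}. To our knowledge, none has been shown to run in time $O(\OPT(X))$.

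\paragraph{Trees with many fingers.} One can also strengthen the benchmark. Let $\OPT_k(X)$ be the cost of the best offline BST with $k$ persistent fingers, each of which may move and rotate. Refining a construction of Demaine, Iacono, Langerman and \"Ozkan~\cite{DILO13}, Chalermsook, Goswami, Kozma, Mehlhorn and Saranurak proved that $\OPT(X)=O(\log k)\cdot\OPT_k(X)$, and that the factor $\log k$ is needed~\cite{CGKMS18}. They asked how close an online BST, in particular a deterministic one, can come to this factor. Their own online algorithm is randomized and competes only with trees that \emph{never rotate}. Its ratio is $O(\log k)$ times the competitive ratio of a $k$-server algorithm, which gives $O(\log^3k)$ with the recent bound of~\cite{OAI26}. When rotations are allowed, the best ratio we know of is $O(\log k\cdot\log\log n)$, obtained by combining their simulation with Tango trees.

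\paragraph{Our Contribution.} Our starting point is the Belga B-tree of Demaine, Iacono, Koumoutsos and Langerman~\cite{DIKL19}. It rests on two observations. A node with polylogarithmically many keys can hold an entire preferred path of a Tango tree, so a change of path costs $O(1)$ node operations. Conversely, a BST can imitate a large node at logarithmic cost. We add a second kind of large node, which holds everything visited during an \emph{epoch} of consecutive requests.

After defining the models (\S\ref{s:model}), we prove a lower bound on $\OPT_k$ that, unlike the one obtained through~\cite{CGKMS18}, does not lose a factor $\log k$ (\S\ref{s:lb}). We then present the epoch tree (\S\ref{s:ram}). It serves predecessor queries, insertions and deletions in total time $O(\OPT_k(X)+n)$ for $k=w^{O(1)}$, where $w$ is the word size. In particular its running time is $O(\OPT(X)+n)$. The stronger bound is out of reach for comparison-based structures, since random queries among $k$ keys cost a $k$-finger tree $O(1)$ each.

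In \S\ref{s:transform} we return to the BST model. Any deterministic $c$-competitive BST can be turned into one that serves $m\ge n$ searches at cost $O(c\cdot\OPT_k(X)+m\log k)$. Hence the best ratio $\rho_k$ against $k$ fingers satisfies $\rho_k=\Theta(\rho_1+\log k)$. This determines $\rho_k$ for $k=\log^{\Omega(1)}n$, and for smaller $k$ it reduces the problem to the case of one finger. We do not resolve the dynamic optimality conjecture itself, nor its pointer-machine version.

\section{The models of computation}
\label{s:model}

Keys are integers. The input is an initial set of $n$ keys and a sequence $X$ of $m$ requests. A request with \emph{argument} $y$ asks for the largest key that is at most $y$, inserts the absent key $y$, or deletes the present key $y$. The set is never empty. A query whose argument is present is called a \emph{search}. We write $\log x$ for $\log_2\max(2,x)$.

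\subsection{The $k$-finger model}

We identify the nodes of a BST with their keys. The \emph{interval} $I(p)$ of a node $p$ is the open interval between its nearest smaller ancestor and its nearest larger ancestor, with $\pm\infty$ for a missing ancestor. The subtree of $p$ consists of the keys in $I(p)$. The key $p$ cuts $I(p)$ into two open intervals, its \emph{slots}.

A \emph{$k$-finger tree} is a BST with $k$ pointers to nodes, called fingers, which keep their positions between requests. Its unit-cost operations are the following.
\begin{itemize}
\item Move a finger to the parent or to a child of its node.
\item Rotate the edge between the node of a finger and its parent. All fingers stay on their nodes.
\item To insert $y$, attach $y$ as a leaf below the node of a finger, and move that finger to $y$.
\item To delete $y$, remove $y$ when it is a leaf that holds a finger. The fingers on $y$ move to its parent.
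\end{itemize}
To serve a query for $y$, some finger must be on $y$ during the request. If $y$ is absent, its predecessor and successor, when they exist, must be visited instead. The cost of an execution is $m$ plus the number of operations. We let $\OPT_k(X)$ be the least cost over all executions, initial trees and initial finger positions. For searches this is the dynamic model of~\cite{CGKMS18}. Updates take place at the leaves, in the spirit of~\cite{WDS06}.

\paragraph{Relation with the BST model.} In the BST model there is one pointer, which starts each request at the root, and $\OPT(X)$ is the optimal cost. A finger can walk back to the root for no more than the cost of the request it has just served. Thus $m\le\OPT_k(X)\le\OPT_1(X)=O(\OPT(X))$. A set of nodes is a \emph{top part} of a BST if it is closed under taking ancestors. A top part $D$ can be rearranged into any other BST on $D$ with $O(|D|)$ operations, leaving the subtrees that hang from it unchanged (see~\cite{DHIKP09}).

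\subsection{The word RAM}

Keys and addresses fit in words of $w$ bits, and the standard operations on words, including multiplication, take constant time. We use the dynamic fusion trees of P\u{a}tra\c{s}cu and Thorup, which build on the work of Fredman and Willard~\cite{FW93}.

\begin{lemma}[\cite{PT14}]
\label{lem:fusion}
A set of $s$ integers of $w$ bits can be maintained deterministically in $O(s)$ words, so that insertions, deletions, and predecessor and successor queries take time $O(1+\log s/\log w)$.
\end{lemma}

We call this structure a \emph{fusion node} when $s=w^{O(1)}$. All its operations then take constant time.

\section{Lower bounds: counting switches against $k$ fingers}
\label{s:lb}

The interleave bound~\cite{Wil89,DHIP07} counts how often the requests alternate between the two sides of each node of a reference tree. It fails for $k$ fingers, because a finger parked on each side makes alternation free. In this section we show that it becomes valid again if each node is counted at most once per epoch.

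\paragraph{Notation.} An \emph{epoch} is a block of consecutive requests. Fix an execution of a $k$-finger tree and an epoch. A node is \emph{touched} if, during the epoch, it holds a finger or is an endpoint of a rotated edge. Every node that is inserted or deleted is touched.

\begin{lemma}
\label{lem:cells}
Suppose that the execution performs $t$ operations in the epoch.
\begin{enumerate}[(i)]
\item At most $k+t$ nodes are touched.
\item The interval of an untouched node does not change during the epoch.
\item Define the \emph{cell} of a touched node $x$ as the smallest slot of an untouched node that contains $x$, or the whole line if there is none. All nodes visited by one finger have the same cell, which we call the cell of the finger. The cell of every touched node is the cell of some finger.
\end{enumerate}
\end{lemma}

\begin{proof}
Each operation touches at most one new node, which gives (i). A rotation changes the intervals of its two endpoints only. Attaching or removing a leaf changes no other interval. This gives (ii).

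By (ii), the untouched nodes whose intervals contain $x$ are the untouched ancestors of $x$ whenever $x$ is in the tree. Their slots containing $x$ are nested, so the cell of $x$ is well defined and does not depend on time. If two touched nodes are parent and child at some moment, they lie in the same slots of the same untouched ancestors, so they have the same cell. Every operation involves the node of a finger and one of its neighbors, and (iii) follows.
\end{proof}

\paragraph{Reference trees and switches.} A \emph{reference tree} is a full binary tree whose nodes are labeled with intervals of integers, called \emph{ranges}. The range of an internal node is the disjoint union of the ranges of its two children, which are its \emph{sides}. We require each side to contain a key at all times. The reference tree may change between epochs, but an internal node keeps the same sides from its creation to its destruction.

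Every internal node has a preferred side, and a \emph{switch} changes it to the other side. We consider switches that obey two rules.
\begin{enumerate}[(S1)]
\item A node is switched at most once per epoch.
\item A node is switched only to a side that contains the argument of a request of the current epoch.
\end{enumerate}

\begin{theorem}
\label{thm:lb}
Consider $E$ consecutive epochs in which the reference tree has height at most $H$, and in which $\nu$ different internal nodes appear. Suppose that a $k$-finger tree serves these epochs with $C$ operations. Then any sequence of switches that obeys (S1) and (S2) has length at most $\nu+2C+6kHE$.
\end{theorem}

\begin{proof}
We use the transition points of~\cite{DHIP07}, in the following form. A key $z$ is a \emph{transition} of an internal node $v$ if $z$ lies in one side of $v$, no endpoint of $I(z)$ lies in that side, and some endpoint of $I(z)$ lies in the other side.

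Every $v$ has a transition. Indeed, let $\ell$ and $r$ be the shallowest keys of its two sides. The endpoints of $I(\ell)$ are proper ancestors of $\ell$, so they are not in the side of $\ell$, and likewise for $r$. One of the two keys, say $\ell$, is the shallowest key in the range of $v$, and so it is a proper ancestor of $r$. Then $I(r)$ has an endpoint in $[\ell,r)$. This endpoint lies in the side of $\ell$, so $r$ is a transition.

At any moment, a key $z$ is a transition of at most one node. The nodes whose ranges contain $z$ lie on a path. If $v'$ is below $v$ on this path, then the range of $v'$ is contained in the side of $v$ that contains $z$. So if $z$ is a transition of $v$, no endpoint of $I(z)$ lies in the range of $v'$.

Call $v$ \emph{paid} in an epoch if a key that is a transition of $v$ at the start of the epoch is touched in it. Call $v$ \emph{exempt} in an epoch if its range contains an endpoint of the cell of a finger. In an epoch with $t$ operations, at most $k+t$ nodes are paid. There are at most $2k$ endpoints, so at most $2kH$ nodes are exempt. In total, there are at most $C+3kHE$ pairs of a node and an epoch in which it is paid or exempt.

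Consider two consecutive switches of $v$. By (S1), they occur in epochs $e'<e$. We claim that $v$ is paid or exempt in one of the epochs $e',\dots,e$. Suppose that it is paid in none of them, and let $z$ be a transition of $v$ at the start of $e'$. By Lemma~\ref{lem:cells}(ii) and induction, $z$ is untouched and $I(z)$ is unchanged in all these epochs. Let $\sigma$ be the side that contains $z$. Then $I(z)$ contains all of $\sigma$, but not the whole range of $v$.

The two switches go to opposite sides. By (S2), one of $e'$ and $e$ has a request whose argument $y$ is in $\sigma$. A key $x\in\sigma$ is touched in that epoch: either $y$ itself or, since $\sigma$ contains a key, the predecessor or successor of $y$. As $z$ is untouched and $x\in I(z)$, the cell of $x$ is contained in $I(z)$. This cell therefore meets the range of $v$ without containing it, so one of its endpoints lies in that range. By Lemma~\ref{lem:cells}(iii), $v$ is exempt, which proves the claim.

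Charge each switch of $v$, except the first, to the pair given by the claim. An epoch belongs to at most two of the intervals $[e',e]$ of $v$, so no pair is charged more than twice.
\end{proof}

\section{Epoch trees}
\label{s:ram}

In this section we describe the word-RAM dictionary. Fix an integer constant $a\ge1$ and let
\[
k=w^a,\qquad K=w^{a+1},\qquad b=4K .
\]
The requests are divided into epochs of $K$ requests each, except that the last epoch may be shorter.

\paragraph{High-level overview of the structure.} As in Tango trees and Belga B-trees, a request follows preferred paths of a reference tree and switches the nodes at which it leaves them. Those structures store the preferred paths explicitly, and must cut and join them. We avoid this, because a preferred path is part of the path from the root to the leaf where it ends. One fusion node per leaf is therefore enough to find exits, and a switch only moves a pointer to a leaf. To obey (S1), we freeze every node that has been visited in the current epoch. One more fusion node lets a request cross the whole frozen part in constant time.

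\paragraph{The reference tree.} The range of the root is the set of all $w$-bit integers. The leaves are called \emph{buckets}. They form a linked list, and each stores the keys of its range in a fusion node. We write $y\in\beta$ if $y$ is in the range of the bucket $\beta$. At the start of each epoch the following invariants hold.
\begin{enumerate}[(I1)]
\item Each child of an internal node $v$ has at least a quarter of the buckets below $v$.
\item Each bucket has at most $4b$ keys, and at least $b$ keys unless it is the only bucket.
\end{enumerate}
By (I1), the height is at most $H=3w$. By (I2), each side of an internal node contains a key throughout the epoch, and each bucket has $w^{O(1)}$ keys.

Each node stores its range, its depth and the number of buckets below it. Each internal node also stores its preferred child. Each node $u$ that is not a preferred child, including the root, stores $\last(u)$, the bucket reached from $u$ by following preferred children. For a bucket $\beta$ and an integer $y\notin\beta$, let $\exit(\beta,y)$ be the lowest ancestor of $\beta$ whose range contains $y$. We prove the next lemma at the end of the section.

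\begin{lemma}
\label{lem:maintain}
Given the initial keys in sorted order, the reference tree can be built, and repaired between epochs, in total time $O(n+m)$ and linear space. The number of internal nodes ever created is $O(n+m)$, each of them keeps its sides while it exists, and $\exit(\beta,y)$ can be computed in constant time.
\end{lemma}

\paragraph{The algorithm.} We keep the set $V$ of buckets reached in the current epoch in a fusion node, ordered by the left ends of their ranges. It is emptied when the epoch ends. The members of $V$ and their ancestors are called \emph{frozen}. A request with argument $y$ finds its bucket as follows.
\begin{enumerate}
\item If $V$ is empty, let $u$ be the root. Otherwise find the at most two neighbors of $y$ in $V$. If one of them contains $y$, return it. If not, let $v$ be the deepest of the nodes $\exit(\beta,y)$ over these neighbors $\beta$, and let $u$ be the child of $v$ whose range contains $y$.
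\item Set $\beta\gets\last(u)$. While $y\notin\beta$, do the following. Let $v=\exit(\beta,y)$, let $v_0$ be its preferred child, and let $v_1$ be its other child. Set $\last(v_0)\gets\beta$, make $v_1$ the preferred child of $v$, and set $\beta\gets\last(v_1)$.
\item Set $\last(u)\gets\beta$, insert $\beta$ into $V$, and return $\beta$.
\end{enumerate}
The request is then carried out in the fusion node of the bucket. If a query finds no predecessor there, its answer is the largest key of the previous bucket, if there is one.

\paragraph{Bounding the cost.} We first relate the time of a request to its switches.

\begin{lemma}
\label{lem:request}
The algorithm is correct, its switches obey (S1) and (S2), and a request with $s$ switches takes time $O(1+s)$.
\end{lemma}

\begin{proof}
We maintain the invariant that the preferred child of a frozen internal node is frozen. Among the buckets of $V$, the one with the deepest common ancestor with the bucket of $y$ can be taken to be a neighbor of $y$. So if Step~1 does not return, $u$ is the highest unfrozen node whose range contains $y$. By the invariant, $u$ is not a preferred child, and $\last(u)$ is available.

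Throughout Step~2, $\beta$ is the end of the preferred path that starts at $u$. Both $\beta$ and $y$ lie in the range of $u$, so $v$ is on this path. Its child $v_0$ leads to $\beta$, and the range of $v_1$ contains $y$. After the switch, $v_0$ starts a preferred path that ends at the old $\beta$, and the path from $u$ ends at the old value of $\last(v_1)$. No other preferred path changes. Hence all stored values of $\last$ are correct after Step~3.

Successive nodes $v$ are strictly deeper, and each is switched toward $y$. They are unfrozen before the request. They lie on the final preferred path from $u$, whose nodes are exactly those that Step~3 freezes. This gives (S1) and (S2), and preserves the invariant. Finally, $|V|\le K=w^{O(1)}$, so Steps~1 and~3 and each iteration of Step~2 take constant time.
\end{proof}

\begin{theorem}
\label{thm:ram}
For every constant $a$, the epoch tree is a deterministic linear-space dictionary that is built from $n$ sorted keys and serves any sequence $X$ of predecessor queries, insertions and deletions in total time
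\[
O(\OPT_{w^a}(X)+n).
\]
In particular, its total time is $O(\OPT(X)+n)$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:maintain} and~\ref{lem:request}, the time is $O(n+m)$ plus a constant per switch. Apply Theorem~\ref{thm:lb} to the $E\le m/K$ complete epochs and an optimal $k$-finger execution. We have $\nu=O(n+m)$ and $6kHE\le18m$. An incomplete last epoch has at most one switch per internal node, that is, $O(n+m)$ switches. So there are $O(\OPT_k(X)+n+m)$ switches in all, and $m\le\OPT_k(X)$.
\end{proof}

\paragraph{Operations on the reference tree.} It remains to prove the lemma that we deferred.

\begin{proof}[Proof of Lemma~\ref{lem:maintain}]
The \emph{separator} of an internal node is the smallest integer of its right side. Each bucket $\beta$ stores the separators of its ancestors in a second fusion node, with pointers to these ancestors. If $y$ lies to the right of $\beta$, then $\exit(\beta,y)$ is the ancestor with the largest separator that is at most $y$. If $y$ lies to the left, it is the ancestor with the smallest separator larger than $y$. This fusion node takes $O(H)=O(b)$ time and space to build. By (I2), the total space is linear.

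Any set of at least $3b/2$ keys can be divided into consecutive groups of between $3b/2$ and $3b$ keys. Initially we form the buckets in this way, or form a single bucket if $n<3b/2$, and we build a perfectly balanced tree on them. This takes time $O(n)$.

At the end of an epoch we inspect the buckets of $V$, which are the only ones that may have changed. While some bucket violates (I2), we \emph{regroup} it. That is, we collect the keys below its parent, divide them into groups as above, and replace the subtree of the parent by a perfectly balanced tree with the same range. If the bucket is the root, we do this for the bucket itself. By (I1), the parent has at most four buckets below it. Each has between $b-K$ and $4b+K$ keys, so we collect at least $2(b-K)=3b/2$ keys and at most $O(b)$. A regrouping thus takes time $O(b)$ and changes the number of buckets by $O(1)$. The violating bucket has received at least $b/2$ updates since its creation, so there are $O(m/b)$ regroupings.

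After each regrouping we restore (I1) by partial rebuilding~\cite{Ove83}. We update the bucket counts of the ancestors, and rebuild the subtree of the highest violating ancestor, if any, into a perfectly balanced tree on the same buckets. If a violating node has $s$ buckets, then $\Omega(s)$ regroupings have taken place below it since it was created. Each regrouping is below at most $H$ nodes. So the rebuilt subtrees contain $O(H)$ buckets per regrouping, amortized.

Whenever a subtree is replaced, all its internal nodes count as new, and prefer their left children. The other internal nodes keep their sides. We recompute the fields of the new nodes and the separator structures of the buckets in the subtree, in time $O(H)$ per bucket. We also correct $\last$ at the top of the preferred path that contains the root of the subtree, in time $O(H)$. The amortized time per regrouping is $O(b+H^2)=O(b)$, for a total of $O(m)$. This also bounds the number of nodes created.
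\end{proof}

\section{Transforming any online BST to compete with $k$ fingers}
\label{s:transform}

In this section all requests are searches, $k\le n$, and the online algorithm works in the BST model. The plan is to serve each epoch with one large node at the top of the tree. When the epoch ends, its distinct keys are passed \emph{in increasing order} to a given BST algorithm. For a sequence divided into epochs, we call the sequence produced in this way its \emph{sorted version}. Sorting hides the order of the searches within an epoch, and we show that this order is all that the extra fingers gain.

\paragraph{Serving an epoch.} We use the following fact from~\cite[Section~3]{DIKL19}, which follows~\cite{DHIP07}. If one red-black tree hangs from another inside a BST, the two can be merged with $O(\log s)$ operations, where $s$ is their total size.

\begin{lemma}
\label{lem:serve}
Let $R$ be a BST, and let $U$ be the union of the search paths in $R$ to the keys of an epoch of $K$ searches. Starting from $R$, the epoch can be served online, and $R$ can then be restored, at cost $O(|U|+K\log K)$. Moreover, any BST execution that starts from $R$ and searches for these keys, in any order, has cost at least $|U|$.
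\end{lemma}

\begin{proof}
We keep the part of $U$ seen so far as a red-black tree at the top, with unchanged subtrees of $R$ hanging from it. A search descends this tree and, if needed, continues along a path $Q$ in a hanging subtree. We rearrange $Q$ into a red-black tree and merge it into the top one. The search costs $O(|Q|+\log|U|)$, and the paths $Q$ partition $U$. At the end $U$ is a top part, so restoring $R$ costs $O(|U|)$. The first claim follows from $K\log|U|=O(K\log K+|U|)$.

For the second claim, a node that the pointer never visits is never rotated, and keeps its interval. If it belongs to $U$, it remains an ancestor of a searched key, which therefore cannot be reached from the root.
\end{proof}

\paragraph{The cost of the sorted version.} The next proof uses the hands and tendons of~\cite{DILO13,CGKMS18} and the folklore representation of a deque by two stacks. Those papers pay to reach a finger at every operation. We pay for all the fingers once per epoch.

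\begin{lemma}
\label{lem:sorted}
Suppose that a $k$-finger tree serves $E$ epochs with $C$ operations, and let $Y$ be their sorted version. Then $\OPT(Y)=O(C+kE+n)$.
\end{lemma}

\begin{proof}
Let $T$ be the $k$-finger tree at the boundary of an epoch, and let $F(y)$ be the set of fingers in the subtree of a node $y$. Call $y$ \emph{free} if $F(y)$ is empty. A \emph{joint} is the root, a node that holds a finger, or a node with fingers in both slots. There are at most $2k$ joints. The remaining nodes form at most $2k$ downward paths, the \emph{tendons}, and two of them are in the same tendon exactly when they have the same set $F$.

Divide each tendon into two \emph{halves}, according to the slot that contains the fingers. There are at most $4k$ nonempty halves. Within a half, the order by key is the order by depth or its reverse. The keys between two consecutive nodes of a half are all free, and they fill one slot of the deeper of the two.

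\emph{The layout.} Choose one node of each nonempty half as its \emph{pivot}. We represent $T$ by the following BST, its \emph{layout}. The top part consists of the joints and of the smallest node, the pivot and the largest node of each half, in any shape. In each half, the nodes strictly between the smallest node and the pivot form a path of right children. The nodes strictly between the pivot and the largest node form a path of left children. The maximal free subtrees of $T$ hang in their places with their shapes unchanged. The first layout has median pivots and is built at cost $O(n)$.

\emph{The effect of an epoch.} Let an epoch with $t$ operations turn $T$ into $T'$. We draw three consequences from Lemma~\ref{lem:cells}.
\begin{enumerate}[(a)]
\item An untouched node keeps its interval, and no finger enters or leaves one of its slots. So it keeps its status as a free node, a joint or a member of a half. Two untouched nodes share a half of $T$ if and only if they share a half of $T'$.
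\item A slot of an untouched node that has no finger contains no touched node. The subtree in that slot is therefore the same in $T$ and $T'$.
\item In both $T$ and $T'$, the untouched nodes of a half are consecutive in it. To see this, suppose that a touched node $x$ lies on a tendon below an untouched node $y$ and above an untouched node $y'$. The finger with the same cell as $x$ belongs to $F(y)=F(y')$. Its cell is then contained in $I(y')$, which does not contain $x$, a contradiction.
\end{enumerate}
The \emph{core} of a half consists of its untouched nodes except the smallest and the largest of them. A half of $T$ is \emph{kept} if its pivot is in its core. The half of $T'$ that contains this core inherits the pivot. Every other half of $T'$ gets a median as its pivot.

Call a node \emph{dormant} if it is untouched and free, or if it is in the core of a kept half and is not the pivot. Let $D$ be the set of all other nodes. The subtree of a dormant node is the same in the two layouts, and contains only dormant nodes. For a free node this follows from (b). For a core node, the subtree consists of the part of the core from this node up to the pivot, the pivot excluded, together with the adjacent free subtrees. By (c), each of these free subtrees lies between two untouched nodes of the half, so (b) applies to it.

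Thus $D$ is a top part of both layouts, with the same hanging subtrees. It contains every touched node, and hence every key searched in the epoch. We rearrange $D$ into a path of right children and rotate its nodes to the root in increasing order, serving the sorted searches on the way. Then we rearrange $D$ into the layout of $T'$. All this costs $O(|D|)$.

\emph{Amortization.} The set $D$ consists of at most $k+t$ touched nodes, $O(k)$ further nodes, and the nodes of the halves that are not kept. The \emph{imbalance} of a half is the absolute difference between the numbers of its nodes on the two sides of its pivot. Let the potential be the sum of the imbalances.

Suppose that a half with $s$ nodes, $r$ of them touched, is not kept. By (c), all its nodes on one side of the pivot are touched. Its imbalance is then at least $s-1-2r$, and this imbalance is removed from the potential. The kept halves lose and gain only touched nodes, so their imbalances grow by at most $2(k+t)$ in total. The halves with new pivots have imbalance at most one each. Hence $|D|$ plus the change in potential is $O(k+t)$. The initial potential is $O(k)$, and summing over the epochs proves the lemma.
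\end{proof}

\paragraph{The transformation.} We can now state the main result of this section.

\begin{theorem}
\label{thm:transform}
Let $A$ be a deterministic online BST that, from a fixed initial tree, serves every search sequence $Y$ at cost at most $c\,(\OPT(Y)+n)$, where $c\ge1$. Then there is a deterministic online BST that, for every $k\le n$, serves every sequence $X$ of $m$ searches at cost
\[
O\big(c\,(\OPT_k(X)+n)+(m+n)\log k\big).
\]
\end{theorem}

\begin{proof}
We find a suitable epoch length by doubling. Divide $X$ into phases of $n$ searches. Each phase is divided into stages $0,1,2,\dots$, and stage $j$ uses epochs of $K_j=2^{2^j}$ searches. The end of a phase also ends the current epoch and stage.

At the start of a stage we rebuild the initial tree of $A$, at cost $O(n)$, and restart $A$. We serve each epoch by Lemma~\ref{lem:serve}, with $R$ the current tree of $A$. We then compute what $A$ would do on the sorted keys of the epoch. If the total cost of $A$ in stage $j$ would stay at most $2^jn$, we perform these operations. Otherwise we \emph{abandon} the stage and move to stage $j+1$.

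By the second claim of Lemma~\ref{lem:serve}, the sets $U$ of all but the last epoch of stage $j$ have total size at most $2^jn$. The last one has size at most $n$. So stage $j$ costs $O(2^jn)$, and a phase whose last stage is $J$ costs $O(2^Jn)$.

Fix an optimal $k$-finger execution, and let $C$ be the number of its operations in the phase. If $J=0$ or $K_{J-1}<k$, then $2^J\le2\log k$. Otherwise stage $J-1$ was abandoned, and it had $E\le n/k+1$ epochs. Let $Y$ be their sorted version. By Lemma~\ref{lem:sorted},
\[
2^{J-1}n<c\,(\OPT(Y)+n)=O\big(c\,(C+n)\big).
\]
In both cases the phase costs $O(c\,(C+n)+n\log k)$. We sum over the $\lceil m/n\rceil$ phases and use $m\le\OPT_k(X)$.
\end{proof}

The same two lemmas turn the multiplicative factor of~\cite{CGKMS18} into an additive term for offline trees.

\begin{corol}
\label{cor:offline}
For every sequence $X$ of $m$ searches, $\OPT(X)=O(\OPT_k(X)+m\log k+n)$.
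\end{corol}

\begin{proof}
Use epochs of $k$ searches, and let $Y$ be their sorted version. Serve each epoch by Lemma~\ref{lem:serve}, and then follow an optimal execution of $Y$ on its sorted keys. The cost is $O(\OPT(Y)+m\log k)$, and Lemma~\ref{lem:sorted} bounds $\OPT(Y)$.
\end{proof}

Let $\rho_k$ be the infimum of the values $\rho$ for which some deterministic online BST on $n$ keys serves every search sequence $X$ at cost at most $\rho\,(\OPT_k(X)+n)$.

\begin{corol}
\label{cor:ratio}
For $2\le k\le n$ we have $\rho_k=\Theta(\rho_1+\log k)$. In particular $\rho_k=O(\log k+\log\log n)$, and $\rho_k=\Theta(\log k)$ if $k=\log^{\Omega(1)}n$.
\end{corol}

\begin{proof}
Since $\OPT_1(X)=O(\OPT(X))$, Theorem~\ref{thm:transform} applies with $c=O(\rho_1)$ and gives the upper bound. Since $\OPT_k(X)\le\OPT_1(X)$, we have $\rho_k\ge\rho_1$.

For the bound $\rho_k=\Omega(\log k)$, which was observed in~\cite{CGKMS18}, repeat the bit-reversal permutation of $2^{\lfloor\log k\rfloor}$ keys many times. Every BST pays $\Omega(\log k)$ per search~\cite{Wil89}, while a tree with a finger on each of these keys pays $1$.

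Finally, Tango trees have cost $O((\OPT(X)+n)\log\log n)$~\cite{DHIP07}. Corollary~\ref{cor:offline} with $k=1$ then gives $\rho_1=O(\log\log n)$.
\end{proof}

\section{Open Problems}
\label{s:open}

Epoch trees read the bits of their keys. It remains open whether a comparison-based structure can run in time $O(\OPT(X)+n)$. For successful searches, the only step of \S\ref{s:ram} that seems to need a new idea is finding the exit from a preferred path with few comparisons.

Corollary~\ref{cor:ratio} leaves $\rho_k$ undetermined for $k=\log^{o(1)}n$. Any improvement for one finger extends the range in which $\rho_k=\Theta(\log k)$, and a deterministic dynamically optimal BST would extend it to all $k$. It would also be interesting to know whether splay trees or the greedy algorithm achieve this ratio without an explicit division into epochs.

A third question concerns augmented trees. A BST can report the rank of a key in the time it takes to find it. Can the epoch tree support rank and selection within the bound of Theorem~\ref{thm:ram}?

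\end{document}
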